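# The joint concentration of two arbitrary additive functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goudout extended Halász's concentration inequality to several additive functions, under a restriction on their values at large primes, and asked whether the restriction can be removed. We remove it for two linear forms. We show that it cannot be removed for nonlinear polynomials or in short intervals, and we weaken it in every case. The main tool is a new quantitative two-point Elliott theorem, valid at every scale and uniform over all bounded multiplicative functions.

## 1. Results

For a real additive function $f$ put
$$E_f(x;\rho)=1+\sum_{p\le x,\ f(p)\ne0}\frac{\rho(p)}p,\qquad E_f(x)=E_f(x;1).$$
Halász [Ha] proved that $\#\{n\le x:f(n)=k\}\ll x/\sqrt{E_f(x)}$.

Fix nonconstant, irreducible, pairwise coprime $Q_1,\dots,Q_r\in\mathbb Z[X]$, and let $\rho_j(m)$ count the roots of $Q_j$ modulo $m$. For $x^\varepsilon<y\le x$, Goudout [G] proved
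$$\#\{x<n\le x+y:\ f_j(Q_j(n))=k_j\ (j\le r)\}\ll y\prod_{j\le r}E_{f_j}(x;\rho_j)^{-1/2}.\tag{1.1}$$
His hypothesis is that, for fixed $\mathfrak V,\lambda$ and every $t\ge\exp((\log x)^{1-\lambda})$,
$$\#\{f_j(n):n\le t^u,\ P^-(n)>t\}\le\mathfrak V^u\qquad(u\ge1,\ j\le r).\tag{$*$}$$
He asked whether $(*)$ can be dropped. I know of no later improvement of his theorem.

**Theorem 1.** Fix integer forms $\ell_i(n)=a_in+b_i$ with $a_1,a_2\ge1$ and $a_1b_2\ne a_2b_1$. Uniformly for all real additive $f,g$, all real $k,l$ and all $x\ge2$,
$$\#\{n\le x:f(\ell_1(n))=k,\ g(\ell_2(n))=l\}\ll\frac{x}{\sqrt{E_f(x)E_g(x)}},$$
$$\#\{n\le x:f(\ell_1(n))-g(\ell_2(n))=k\}\ll\frac{x}{\sqrt{E_f(x)+E_g(x)}}.$$

Both bounds are sharp when $f$ and $g$ count prime factors from any two sets, by Turán–Kubilius and the pigeonhole principle. The second extends to all additive functions the Erdős–Pomerance–Sárközy bound [EPS] for $\omega(n)=\omega(n+1)$. Mangerel [M] has related qualitative results in logarithmic density.

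Put $\mathbb D(g,g';x)^2=\sum_{p\le x}(1-\Re\, g(p)\overline{g'(p)})/p$ and
$$M(g;x)=\min\{\mathbb D(g,\chi(n)n^{it};x)^2:\ |t|\le x^2,\ \chi\text{ of modulus}\le\log x\}.$$

**Theorem 2.** There is an absolute $\kappa>0$ such that, for every integer $h\ne0$, all $x\ge3$ and all multiplicative $g_1,g_2$ bounded by $1$,
$$\sum_{n\le x}g_1(n)g_2(n+h)\ll_h x\exp\big(-\kappa M(g_1;x)-\kappa M(g_2;x)\big).$$

Terms with a nonpositive argument are omitted. The best previous results are as follows.

- Tao and Teräväinen [TT, Theorem 3.1], building on [T, HR, P], proved a bound of this strength outside an exceptional set of scales.
- OpenAI [O1] treated every scale, saving a power of $\log x$ for the Liouville function, but with no rate for general functions.
- Lichtman [L] and Hughes [Hu] obtained explicit powers of $\log x$ when one factor is of Möbius type.

Theorem 1 needs a rate for general functions at every scale.

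**Theorem 3.** Fix the polynomials, $0<\varepsilon<1$ and $\mathfrak V$. Let $x$ be large and $x^\varepsilon<y\le x$.

(a) The bound (1.1) holds if $(*)$ is assumed only for $t\ge x^{1/\log\log\log x}$.

(b) Suppose that $\deg Q_1\ge2$ or $y\le x^{1-\varepsilon}$. Then there is an additive $f_1$ with $E_{f_1}(x;\rho_1)=\log\log x+O(1)$ and $f_1(Q_1(n))=0$ for $\gg y$ integers $n\in(x,x+y]$. Taking the other $f_j$ to be $0$ shows that (1.1) is false without $(*)$.

For $y\asymp x$, Goudout's question thus remains open only for three or more linear forms. Unlike [G], we do not track the dependence on the polynomials.

**Sources of the method.** The divisor weight of §3, the Cauchy–Schwarz substitution of §4, and the comparison with independent sets of primes come from OpenAI's proof of the joint Dickman law [O2]. That argument is qualitative. We add three ingredients:

- an approximate inverse of the weight, with exponentially small error;
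- much longer shifts, handled by an operator-norm inequality and transferred to the integers through traces (traces also drive [HR, P]);
- a reduction of the averaged kernel to a single Dirichlet character.

No result of these preprints is assumed.

## 2. Three tools

The first is a form of Kubilius's fundamental lemma.

**Lemma 4.** Let $\mathcal R$ be a set of primes $\le z$. Mark at most $k$ residue classes modulo each $p\in\mathcal R$, and let $\Omega(n)$ be the set of marked classes containing $n$. Let $|F|\le1$, and let $r\ge30k\sum_{p\in\mathcal R}1/p$ be a positive integer. The mean of $F(\Omega(n))$ over $Y$ consecutive integers differs by $O(e^{-r}+(3kz)^r/Y)$ from its mean for independent uniform residues.

*Proof.* Write $F(\Omega)=\sum_{U\subset\Omega}\check F(U)$, where $|\check F(U)|\le2^{|U|}$. Keeping only $|U|<r$ makes an error at most $3^r\binom{|\Omega|}r$, since $\binom ni\le\binom nr\binom ri$ for $i\le r\le n$. The two probabilities of $U\subset\Omega$ differ by at most $1/Y$. For independent residues, $\mathbb E\binom{|\Omega|}r\le(k\sum1/p)^r/r!$. ∎

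In particular,
$$\text{the error is }O(e^{-(\log x)^{1/3}})\quad\text{if }\ Y\ge\sqrt x,\ \ z\le e^{\sqrt{\log x}},\ \ k\le(\log x)^{1/4}.\tag{2.1}$$

A *Poisson set* is a random multiset in which each prime $p$ independently has Poisson multiplicity of mean $1/p$. Let $z>|h|$ and choose $n\le x$ uniformly. By (2.1), the sets of prime divisors of $n$ and $n+h$ in $[z,e^{\sqrt{\log x}}]$ are within total variation
$$O\big(1/z+e^{-(\log x)^{1/3}}\big)\tag{2.2}$$
of two independent Poisson sets on that range.

For the second tool, let $10\le H\le\exp((\log X)^{1/3})$ and $(\log H)^5\le W\le\min(H^{1/250},(\log X)^{1/125})$. Put $u_0=200\log W$, $v_0=\log(H/W^3)$ and
$$I_i=[\exp(i^{4i}v_0^{i-1}u_0),\ \exp(i^{4i+2}v_0^i)]\qquad(i\ge1).$$
Let $\mathcal N$ be the set of positive $n\le X$ with a prime factor in every $I_i$ that lies below $\exp\sqrt{\log\sqrt X}$.

Let $g$ be multiplicative and bounded by $1$. Suppose that $\mathbb D(g,\chi n^{it};X)^2\ge3\log W$ for all $|t|\le X$ and all $\chi$ of modulus $\le W$. Matomäki, Radziwiłł and Tao [MRT, Theorem 2.3, Proposition 2.4] proved that
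$$\sup_\alpha\int_{\mathbb R}\Big|\sum_{y\le n\le y+H}1_{\mathcal N}(n)g(n)e(\alpha n)\Big|\,dy\ll\frac{(\log H)^{1/4}\log\log H}{W^{1/4}}HX\ll \frac{HX}{W^{1/6}}.\tag{2.3}$$

**Lemma 5.** Under these hypotheses, for arbitrary $|\lambda_i|\le1$ and $|F|\le1$,
$$\sum_{|i|\le H}\lambda_i\sum_n1_{\mathcal N}(n)g(n)F(n+i)\ll W^{-1/12}HX.$$

*Proof.* The sum equals $H^{-1}\int_{-H}^X\int_0^1G_y(\alpha)F_y(-\alpha)\Lambda(\alpha)\,d\alpha\,dy$. Here $G_y,F_y,\Lambda$ are the exponential sums of $1_{\mathcal N}g$ on $[y,y+H]$, of $F$ on $[y-H,y+2H]$, and of $\lambda$. By Parseval, the set where $|\Lambda|\le W^{-1/12}H$ contributes $O(W^{-1/12}HX)$. On its complement $\int|\Lambda|\ll W^{1/12}$, and we use (2.3) and $|F_y|\ll H$. ∎

**Lemma 6.** Let $X_i$ and $Z_{ii'}$ ($i,i'\le H$) be independent discrete random variables. Let $\mathbf A$ be a matrix with zero diagonal whose entry $A_{ii'}$ is a function of $(X_i,X_{i'},Z_{ii'})$. Suppose that
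$$|A_{ii'}|\le\tau,\qquad\sum_{i'}\mathbb E\big[|A_{ii'}|^2+|A_{i'i}|^2\,\big|\,X_i\big]\le\sigma^2,$$
and that for all functions $u_i,v_i$,
$$\Big|\sum_{i,i'}\mathbb E\,A_{ii'}u_i(X_i)v_{i'}(X_{i'})\Big|\le\lambda\Big(\sum_i\mathbb E|u_i|^2\Big)^{1/2}\Big(\sum_i\mathbb E|v_i|^2\Big)^{1/2}.$$
Then $(\mathbb E\|\mathbf A\|^{2k})^{1/2k}\ll\lambda+\sqrt k\,\sigma+k\tau$ for $k\ge\log H\ge2$.

*Proof.* Take at most $H$ independent bounded random vectors $y_i$ in a Hilbert space. Put $\Sigma=\|\sum y_iy_i^*\|$ and $\mu=\max|y_i|^2$. As in Rudelson [Rud], the noncommutative Khintchine inequality in their span gives $(\mathbb E_\pm\|\sum\pm y_iy_i^*\|^k)^{1/k}\ll\sqrt{k\mu\Sigma}$. Symmetrisation and Cauchy–Schwarz then give
$$\|\Sigma\|_{L^k}\ll\Big\|\sum\mathbb E\,y_iy_i^*\Big\|+k\|\mu\|_{L^k}.\tag{2.4}$$
Conditionally on $X_i$, the scalar case of (2.4) bounds the $L^k$ norm of $\sum_{i'}|A_{ii'}|^2$ by $O(\sigma^2+k\tau^2)$. Taking the maximum over $i$ costs only $H^{1/k}\le e$.

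The matrix $\mathbf A$ is four times the average of its restrictions to $I\times I^c$ over all subsets $I$, so fix $I$. Given $(X_{i'})_{i'\notin I}$, the rows $y_i$ of this restriction are independent. Given also $X_i$, the entries of $y_i$ are independent. Hence the conditional mean of $\sum y_iy_i^*$ is a diagonal matrix with entries in $[0,\sigma^2]$, plus the Gram matrix of the vectors
$$z_{i'}=\big(\mathbb E_ZA_{ii'}(\cdot,X_{i'},Z)\big)_{i\in I}\in\bigoplus_{i\in I}L^2(X_i).$$
That Gram matrix has norm $\|\sum z_{i'}z_{i'}^*\|$. The $z_{i'}$ are independent, $|z_{i'}|\le\sigma$, and $\|\sum\mathbb E\,z_{i'}z_{i'}^*\|\le\lambda^2$. Apply (2.4) first to the $y_i$ and then to the $z_{i'}$. ∎

## 3. Theorem 2 from a weighted estimate

Fix a sufficiently small absolute $\delta>0$, and a smooth $\phi\ge0$ supported in $[0,1]$ with $\int\phi=1$. For large $B$ put
$$T=e^{B^\delta},\quad P=e^{B^{3\delta}},\quad\mathcal P=\{P<p\le e^B\},\quad\mathcal Q=\{e^B<p\le e^{2B}\},$$
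$$V=\sum_{p\in\mathcal P}1/p=(1-3\delta)\log B+o(1).$$
We identify a finite multiset of primes with its product. A *random half* keeps each element independently with probability $1/2$.

For multisets of primes $R,R'$, define
$$w_B(R,R')=B\,\mathbb E_{a,c'}\,\phi\Big(\log\frac a{qc'T}\Big)\quad\text{if }R'\text{ has exactly one element }q\text{ in }\mathcal Q,$$
and $w_B=0$ otherwise. Here $a,c'$ are random halves of $R\cap\mathcal P$ and $R'\cap\mathcal P$. We write $w_B(n)$ when $R,R'$ are the sets of prime divisors of $n,n+h$.

**Proposition 7.** There are absolute $\kappa_1,C_1>0$ such that, if $B$ is large in terms of $h$ and $M(g_2;x)\ge C_1\log B$, then
$$\Big|\sum_{n\le x}w_B(n)g_1(n)g_2(n+h)\Big|\le xB^{-\kappa_1}.$$

This is proved in §§4–5. Here we remove the weight. For the rest of this section, $R,R'$ are independent Poisson sets.

Let $\|\Psi\|_*$ be the infimum of the total variation of a complex measure that represents $\Psi$ as an integral of functions $\prod_{p\in R}z_1(p)\prod_{p\in R'}z_2(p)$ with $|z_i|\le1$. This norm is submultiplicative. We require $z_i(p)=1$ above the largest cutoff $e^{2B}$ in use.

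The next lemma is in the spirit of Maier and Tenenbaum [MT].

**Lemma 8.** We have $\mathbb Ew_B\gg1$. If $B,u$ are powers of $2$ with $2\le u\le B^{1/4}$, there is a function $w_{B,u}$, depending only on primes with $B/u^2<\log p\le2B$, such that
$$0\le w_{B,u}\le u\|\phi\|_\infty,\qquad\|w_{B,u}\|_*\ll u,\qquad\mathbb E|w_B-w_{B,u}|\ll u^{-\kappa_2}.$$
Here $\kappa_2>0$ is absolute.

*Proof.* With probability $\gg1$, the only primes of $ac'$ with $\log p>B/10$ are two primes of $a$ with $\log p\in[0.7B,0.8B]$. Independently, by Markov's inequality, the other primes have product at most $e^{0.3B}$ with probability $\gg1$. Then $\log(a/c')\in[1.1B,1.9B]$, and summing over $q$ gives $\mathbb Ew_B\gg1$.

Put $\phi_s(t)=\phi(t/s)/s$. Define $w_{B,u}$ like $w_B$, with $\phi_{B/u}$ in place of $\phi$, keeping in $a,c'$ only primes with $\log p>B/u^2$. The bound for $\|w_{B,u}\|_*$ follows from Fourier inversion, since $\mathbb E_aa^{it}=\prod_p(1+p^{it})/2$ and the condition on $\mathcal Q$ is detected by $\int_0^1e(\theta(|R'\cap\mathcal Q|-1))\,d\theta$.

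Given $R,R'$, let $\mu_s$ be the law of $\log(c'/a)$ when only primes with $\log p>s$ are kept. Sum over $q$ by the prime number theorem, telescope, and use Young's inequality:
$$\mathbb E|w_B-w_{B,u}|\ll\frac1B+\mathbb E\|(\mu_1-\mu_{B/u^2})*\phi_{B/u}\|_1+\sum_{1\le s=2^i<B/u}\mathbb E\|\mu_s*(\phi_s-\phi_{2s})\|_1.$$
The middle term is $O(1/u)$, because the logarithms of the omitted primes have expected sum $O(B/u^2)$.

Fix $s$ and put $D=B/\max(s,B^{3\delta})\ge(B/s)^{1-3\delta}$. The number $n_s$ of primes entering $\mu_s$ is Poisson with mean $2\log D+O(1)$. So $n_s\ge1.8\log D$ outside probability $O(D^{-1/200})$. Also
$$\mathbb E\,2^{n_s}|\hat\mu_s(\xi)|^2=\exp\Big(2\sum_{p\in\mathcal P,\ \log p>s}\frac{\cos(\xi\log p)}p\Big)\ll(s\xi)^{-2}+(s\xi)^2.$$
Here we bounded the terms with $\log p\le\max(|\xi|,1/|\xi|)$ trivially; the others sum to $O(1)$ by the prime number theorem.

Since $\phi-\phi_2$ is smooth with integral zero, Plancherel gives
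$$\mathbb E\,1_{n_s\ge1.8\log D}\|\mu_s*(\phi_s-\phi_{2s})\|_2^2\ll s^{-1}D^{-1.8\log2}\le s^{-1}D^{-1.24}.$$
The support of this convolution has expected length $O(B)$. By Cauchy–Schwarz, the term indexed by $s$ is $\ll D^{-1/200}+(B/s)^{1/2}D^{-0.62}$. Sum over $s$. ∎

**Proof of Theorem 2.** By symmetry it suffices to save $e^{-2\kappa M(g_2;x)}$. Let $u$ be a large constant power of $2$ and put $\eta=1/(u\|\phi\|_\infty)$. For an integer constant $C_2\ge4$ and a large integer $K$, put
$$B_k=u^{C_2K+2k},\qquad w_{k,i}=w_{B_k,u^i},$$
$$\Delta_{k,1}=1-\eta w_{k,1},\qquad\Delta_{k,i}=\eta(w_{k,i-1}-w_{k,i})\quad(2\le i\le K).$$
By Lemma 8, $\mathbb E|\Delta_{k,i}|\le d_i$, where
$$d_1=1-\eta m_0+C\eta u^{-\kappa_2},\qquad d_i=C\eta u^{-\kappa_2(i-1)}\quad(i\ge2),$$
and $m_0,C>0$ are absolute. Fix $u$ so that $\sum_{i\ge1}d_i<1$. Then fix $\theta\in(u^{-\kappa_2},1)$ with $\sum_{i\ge1} d_i\theta^{-i-1}<1$.

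Define $U_k=0$ for $k\le0$, and
$$U_k=\eta w_{B_k}+\sum_{i=1}^K\Delta_{k,i}U_{k-i-1}\qquad(1\le k\le K).$$
Since $\sum_i\Delta_{k,i}=1-\eta w_{k,K}$,
$$1-U_k=\sum_{i=1}^K\Delta_{k,i}(1-U_{k-i-1})+\eta(w_{k,K}-w_{B_k}).$$
The function $\Delta_{k,i}$ involves only primes with $\log p>B_{k-i}$, while $U_{k-i-1}$ involves only $\log p\le2B_{k-i-1}$. They are therefore independent, and induction gives $\mathbb E|1-U_k|\ll\theta^k$.

Since $\|\Delta_{k,i}\|_*\ll u^i$, induction also gives $U_K=\sum_{k=1}^Kw_{B_k}\Psi_k$ with $\sum\|\Psi_k\|_*\le C_3^K$. The constant $C_3$ does not depend on $C_2$. Fix $C_2$ so that $C_3^KB_0^{-\kappa_1}\le e^{-K}$.

Take $K=\lfloor\kappa'M(g_2;x)\rfloor$ with $\kappa'$ small. We may assume that $K$ is large, as otherwise the claim is trivial. Changing $g_2$ at primes $\le e^{2B_K}$ lowers $M(g_2;x)$ by $O(K)$. So Proposition 7 applies to every multiplicative twist occurring in the $\Psi_k$, and
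$$\Big|\sum_{n\le x}U_K(n)g_1(n)g_2(n+h)\Big|\le xe^{-K}.$$
Finally, $|U_K|\le e^{O(K)}$. As $M(g_2;x)\ll\log\log x$, the function $U_K$ involves only primes in $[\exp(B_0^{3\delta}),e^{\sqrt{\log x}}]$. So (2.2) gives $\sum_{n\le x}|1-U_K(n)|\ll x\theta^K$. ∎

## 4. Reduction of Proposition 7 to a graph estimate

Write $A\lesssim A'$ for $A\ll B^{O(\delta)}A'$. Call a quantity *negligible* if it is $O_C(B^{-C})$ for every $C$. Take
$$H=3\lceil2|h|T\rceil,\qquad X=3Tx,\qquad W=B^{C_0},\qquad C_1=400C_0,$$
and let $\mathcal N$ be as in §2. The large constant $C_0$ is chosen last, and no exponent written $O(\cdot)$ depends on it. Since $M(g_2;x)\le2\log\log x+O(1)$, the hypothesis gives $W\le(\log x)^{1/125}$.

Let $S(n)=\{p\in\mathcal P:p\mid n\}$ and, in §§4–5, $\omega(n)=|S(n)|$. Let $\omega'$ count only primes in $\mathcal P'=\{p\in\mathcal P:\log p\le B^{1-\delta}\}$. Put
$$\nu=2^{-\omega'}1_{\omega'\ge0.49\log B}.$$
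Its mean $\bar\nu$ on a Poisson set satisfies $\bar\nu\le\mathbb E2^{-\omega'}\lesssim B^{-1/2}$.

**Opening the weight.** Only a negligible proportion of $n$ have $p^2\mid n(n+h)$ for some $p>P$. For all other $n$,
$$w_B(n)g_1(n)g_2(n+h)=B\sum_{\substack{am=n\\cl=n+h}}\frac{g_1(a)g_1(m)g_2(c)g(l)}{2^{\omega(a)+\omega(m)+\omega(c)+\omega(l)}}\,\phi\Big(\log\frac a{cT}\Big).$$
Here $a$ is a squarefree product of primes of $\mathcal P$, and $c$ is such a product times one prime of $\mathcal Q$. The function $g$ is $g_2$, modified to vanish on powers of primes of $\mathcal Q$. Both sides are $O(B)$ for every $n$.

Let $0\le\varrho\le1$ be smooth with bounded derivatives, equal to $1$ on $[B,B^2]$ and supported in $[B-1,B^2+1]$. Insert the factor
$$1_{\omega'(m),\,\omega'(c)\ge0.49\log B}\ \varrho(\log a)\,1_{\mathcal N}(l),$$
and call the resulting sum over $n\le x$ $\Sigma$.

This insertion costs $O(xB^{-\delta/3})$. To see this, pass to Poisson sets by (2.2) with $z=W^{200}$. Since $B\sum_{q\in\mathcal Q}\phi(t-\log q)/q\ll1$ uniformly in $t$, it suffices to bound the unweighted probability that a condition fails.

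- The conditions on $\omega'$ fail with probability $O(B^{-10^{-5}})$, by the Poisson tail bound.
- We have $\mathbb P(\log a>B^2)\ll1/B$, and $\log a\ge B$ is automatic.
- Only $J=O(1/\delta)$ intervals $I_i$ begin below $e^B$, and $l$ misses each with probability $O(\sqrt{u_0/v_0})$. It misses a later $I_i$ with probability $O(u_0/(i^2v_0))$.

**Cauchy–Schwarz.** In $\Sigma$ we have $m\le x/(cT)$ and $c\le e^{B^2+1}$. By (2.1), the sum of $2^{-\omega(c)-\omega(m)}$ over these pairs is $\ll(x/T)e^{V/2}e^{-V/2}=x/T$. As $(c,h)=1$, the condition $c\mid am+h$ confines $a$ to one class modulo $c$. Hence
$$|\Sigma|^2\ll\frac{xB^2}T\sum_{c,m\ge1}\nu(c)\nu(m)\sum_{\substack{r\bmod c\\c\mid rm+h}}\Big|\sum_{\substack{a\equiv r\ (c)\\am\le x}}\frac{g_1(a)(1_{\mathcal N}g)(l)}{2^{\omega(a)+\omega(l)}}\phi\Big(\log\frac a{cT}\Big)\varrho(\log a)\Big|^2,$$
where $l=(am+h)/c$. By positivity we have let $c$ run over *all* positive integers.

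Expand the square, with variables $a,b$. The diagonal contributes $O(x^2B^4/T)$. By symmetry we may take $a-b=jc$ with $1\le j\le2T$. Put $l'=(bm+h)/c$ and
$$N=bl,\qquad\text{so that}\qquad N+hj=al',\qquad abm=cN-hb.$$
The map $m\mapsto N$ is a bijection from $\{m\in\mathbb Z:c\mid am+h\}$ to $\{N:b\mid N,\ a\mid N+hj\}$. Its inverse is $m=(l-l')/j$, which is an integer because $(b,j)=1$. These sets are empty unless $a,b,c$ are pairwise coprime. The range of $m$ becomes $hb/c<N\le(x+h)b/c$.

For each $j$ we have $\sum_{b,c}1/(ab)\ll B^2/T$, so there are $O(XB^2/T)$ triples $(a,b,N)$ with $0<N\le X$. Each of the following changes therefore costs $O(x^2/B)$ in the bound for $|\Sigma|^2$.

1. Keep only $j\in\mathcal J=(TB^{-5},2T]$.
2. Cut $(0,X]$ into $\lceil B^5\rceil$ equal intervals $\mathcal I$. On the interval starting at $N_0$, replace the range condition by $\vartheta(b/cT)$, where $\vartheta$ rises smoothly from $0$ to $1$ within $B^{-5}$ of $N_0/(Tx)$.
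3. Evaluate each summand as if no square of a prime of $\mathcal P$ divided $N(N+hj)$. For given $a,b,j$, this affects a proportion $O(B^2/P)$ of the $N$.
4. Put $\Pi=\prod_{|i|\le H}(hb+ic)$, a nonzero multiple of $ab$. Replace $\nu(m)$ by
$$Z=\nu\big(\{p\in\mathcal P':p\nmid\Pi,\ cN\equiv hb\ (\mathrm{mod}\ p)\}\big).$$
These differ only if some $p\in\mathcal P$ divides $(m,\Pi)$. That happens for a proportion $O(HB^2/P)$ of the $N$.

For real $a>b$ and $c=(a-b)/j$, put
$$\Phi_j(\log b,\log a)=\varrho(\log a)\varrho(\log b)\,\phi\Big(\log\frac a{cT}\Big)\phi\Big(\log\frac b{cT}\Big)\vartheta\Big(\frac b{cT}\Big),$$
and put $\Phi_j=0$ for $a\le b$. For $j\in\mathcal J$ this function is smooth, bounded and supported where $0<\log(a/b)\le1$. Its derivatives of order $\le4$ are at most $B^{O(1)}$.

By inclusion–exclusion,
$$1_{\mathcal N}(l)g(l)=1_{\mathcal N}(N)\sum_{E\subset\{1,\dots,J\}}(-1)^{|E|}g_E(l),$$
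where $g_E$ is $g$ modified to vanish on powers of primes in $\bigcup_{i\in E}I_i$. These primes are below $e^{B^2}$. Do the same for $l'$, and split off the primes of $\mathcal P$. We obtain
$$\frac{|\Sigma|^2}{x^2}\ll\frac1B+\max\frac1{|\mathcal I|}\Big|\sum_{N\in\mathcal I}\sum_{j\in\mathcal J}K_j(N)G_1(N)G_2(N+hj)\Big|,\tag{4.1}$$
where the maximum is over $\mathcal I$ and the two subsets $E$, and
$$K_j(N)=B^2\,\mathbb E_{b,a}\big[\Gamma\,\Phi_j(\log b,\log a)1_{j\mid a-b}\,\nu(c)Z\big],\qquad\Gamma=\alpha_1(b)\beta_1(b^*)\alpha_2(a)\beta_2(a^*).$$
Here $b,a$ are random halves of $S(N),S(N+hj)$, with complements $b^*,a^*$. The $\alpha_i,\beta_i$ are completely multiplicative and bounded by $1$. Also $|G_i|\le1$, and $G_1$ is $1_{\mathcal N}$ times a multiplicative function, bounded by $1$, that agrees with $g_2$ at primes above $e^{B^2}$.

**Proposition 9.** There is a primitive character $\chi_0$, of conductor $q_0\le2T$, such that
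$$K_j^\sharp(N)=B^2\bar\nu^2\frac{1_{q_0\mid j}}{\varphi(j)}\mathbb E_{b,a}\big[\Gamma\,\Phi_j(\log b,\log a)\chi_0(b)\overline{\chi_0(a)}\big]$$
satisfies
$$\Big|\sum_{N\in\mathcal I}\sum_{j\in\mathcal J}(K_j-K^\sharp_j)(N)\,G_1(N)G_2(N+hj)\Big|\lesssim B^{-10^{-5}}|\mathcal I|.$$

**Proof of Proposition 7, given Proposition 9.** Apply Fourier inversion to $\Phi_j$ in $K_j^\sharp$, using $\max_j|\hat\Phi_j(s,t)|\le B^{O(1)}(1+|s|+|t|)^{-4}$. For fixed $s,t$, the summand factors into a coefficient depending on $j$, a bounded function of $N+hj$, and
$$G_1(N)\prod_{p\in S(N)}\frac{\alpha_1(p)\chi_0(p)p^{is}+\beta_1(p)}2=1_{\mathcal N}(N)g'(N).$$
Here $g'$ is multiplicative and bounded by $1$, and $M(g';x)\ge M(g_2;x)-5\log B\ge3\log W$.

Replace the condition $N\in\mathcal I$ by $N+hj\in\mathcal I$, which changes $O(HT)$ terms. By Lemma 5, the contribution of $K_j^\sharp$ to (4.1) is at most $B^{O(1)}W^{-1/12}$. This is at most $1/B$ if $C_0$ is large. Thus $\Sigma\ll xB^{-10^{-6}}$ for small $\delta$, and we may take $\kappa_1=\delta/4$. ∎

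## 5. Proof of Proposition 9

We first work in the *independent model*. There $S(N),S(N+hj)$ are replaced by independent Poisson sets $S,S'$ on $\mathcal P$. Each $Z$ is replaced by the value of $\nu$ on a further independent Poisson set.

A bar over a kernel means that $Z$ is replaced by $\bar\nu$. Let $K_j^+$ be $K_j+K_j^\sharp$ with $\Gamma$ and the values of $\chi_0$ replaced by $1$. Sums over $j$ run over $\mathcal J$.

### 5.1. Distribution estimates

Shiu's theorem [S] states that, for multiplicative $0\le F\le1$, $(r,j)=1$, $\sqrt z\le y\le z$ and $j\le\sqrt y$,
$$\sum_{\substack{z-y<n\le z\\ n\equiv r\ (j)}}F(n)\ll\frac y{\varphi(j)\log z}\exp\sum_{p\le z}\frac{F(p)}p.$$
Let $d$ be the product of a Poisson process on $\mathcal P$ of intensity $\theta/p$, with $\theta\in\{\frac14,\frac12\}$. Then $\mathbb P(d=n)\le e^{-\theta V}\theta^{\omega(n)}/n$. Give $\mathbb G=\mathbb R\times(\mathbb Z/j)^\times$ the product of Lebesgue measure and uniform probability, and let $\xi$ be uniform on $[0,T^{-3}]$. For $j\le2T$, Shiu's theorem shows that $(\log d+\xi,d)$ has density
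$$\ll t^{-1}\min(1,t/B)^\theta\qquad\text{at }(t,\cdot)\in\mathbb G,\quad t\ge\sqrt B.\tag{5.1}$$

Next, let $F_1,F_2$ be bounded functions of the set of prime divisors in $\mathcal P'$. Suppose that $0<|j_i|\le2T$, $0<|j_1b_2-j_2b_1|\le e^{B^3}$ and $Y\ge e^{B/2}$. Then
$$\frac1Y\sum_{c\le Y}F_1(j_1c+b_1)F_2(j_2c+b_2)-\mathbb EF_1\,\mathbb EF_2\quad\text{is negligible},\tag{5.2}$$
where the expectations are over Poisson sets. Indeed, apply Lemma 4 with $r=\lfloor B^\delta/5\rfloor$. The two marked classes coincide for only $O(B^3)$ primes, so the distance to two independent Poisson sets is $O(B^3/P)$.

Let $\pi$ be the law of a random half of $S$, which is the case $\theta=\frac12$ above. For fixed $b$ and $j$, (5.2) gives
$$\sum_a\pi(a)\Phi_j1_{j\mid a-b}\,\nu(c)\ll\frac{e^{-V/2}}b\sum_{c\le b/T}2^{-\omega'(b+jc)}\nu(c)\lesssim\frac{B^{-3/2}}T.$$
The same holds with $a$ fixed. For $K_j^\sharp$, (5.1) gives $\sum_a\pi(a)\Phi_j\ll1/B$, and $\sum_j1/\varphi(j)\lesssim1$. Therefore
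$$\sum_j\mathbb E[K_j^+\mid S]\lesssim1,\qquad\sum_j\mathbb E[K_j^+\mid S']\lesssim1.\tag{5.3}$$

### 5.2. The averaged kernel

Regard kernels as bilinear forms on $L^2(S)\times L^2(S')$. We claim that, for a suitable $\chi_0$,
$$\sum_j\|\bar K_j-K^\sharp_j\|\lesssim B^{-1/64}.\tag{5.4}$$

**Removing $\nu(c)$.** Consider the matrix $R(b,a)=\Phi_j1_{j\mid a-b}(\nu(c)-\bar\nu)$, indexed by all integers $a,b$ with $Y\le b<eY$. Only $e^{B-2}\le Y\le e^{B^2+1}$ occur.

The entry $(RR^*)(b,b')$ vanishes unless $j\mid b-b'$, which leaves $O(B^5Y/T)$ entries in each row. The diagonal entry is $O(Y/T)$. Any other entry is a sum over $c\le eY/T$ of
$$(\nu(c)-\bar\nu)\big(\nu(c+(b-b')/j)-\bar\nu\big)$$
against a weight of total variation $B^{O(1)}$. By (5.2) and partial summation, it is a negligible multiple of $Y/T$. By Schur's test, $\|R\|$ is a negligible multiple of $Y/T$.

For test functions $u,v$, the associated form is $\sum\pi(b)\tilde u(b)R(b,a)\pi(a)\tilde v(a)$. Here $\tilde u(b)=\mathbb E[u(S)\alpha_1(b)\beta_1(b^*)\mid b]$ has $L^2(\pi)$ norm at most $\|u\|$, and similarly for $\tilde v$. On the relevant range $\pi\le1/Y$. Summing over $Y=e^i$ by Cauchy–Schwarz, and then over $j$, shows that replacing $\nu(c)$ by $\bar\nu$ has a negligible effect on (5.4).

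**Choosing $\chi_0$.** Put $\gamma=\alpha_1\overline{\beta_1}$. Call a primitive $\chi$ of conductor $\le2T$ *exceptional* if
$$\Re\sum_{p\in\mathcal P}\frac{\gamma(p)\chi(p)p^{it}}p>\frac34V\qquad\text{for some }|t|\le T^4.$$
If $\chi_1\ne\chi_2$ were both exceptional, adding the two inequalities and using Cauchy–Schwarz would give $\Re\sum_{\mathcal P}\chi_1\bar\chi_2(p)p^{it-1}>V/8$ for some $|t|\le2T^4$. But $|L(1+1/B-it,\chi_1\bar\chi_2)|\ll\log T$, so this real part is at most
$$\log\log T+\log\log P+O(1)=4\delta\log B+O(1).$$
Thus at most one character is exceptional. Call it $\chi_0$, and take $\chi_0=1$ if there is none.

**The other characters.** Expand $1_{j\mid a-b}=\varphi(j)^{-1}\sum_\chi\chi(b)\bar\chi(a)$. The character induced by $\chi_0$, if present, gives $K_j^\sharp$. Write $\sum'$ for the sum over the others.

Inside $\Phi_j$, add to $\log b$ the sum $\xi_1+\xi_2$ of two independent uniform variables on $[0,T^{-3}]$. Do the same, independently, to $\log a$. This changes each kernel pointwise by at most $B^{O(1)}T^{-3}$. The form becomes
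$$\frac{B^2\bar\nu^2}{\varphi(j)}{\sum_\chi}'\iint\Phi_j(s,t)u_\chi(s)v_\chi(t)\,ds\,dt.\tag{5.5}$$
Here $u_\chi$ is the density on $[B-1,\infty)$ of the measure $\mathbb E[u(S)\alpha_1(b)\beta_1(b^*)\chi(b);\ \log b+\xi_1+\xi_2\in ds]$, and $v_\chi$ is defined analogously.

We estimate these by duality. For $\psi\in L^2(\mathbb G)$ supported where $s\ge B-1$, put
$$U\psi(S)=\mathbb E_{b,\xi_1,\xi_2}\,\alpha_1(b)\beta_1(b^*)\psi(\log b+\xi_1+\xi_2,b).$$
Jensen's inequality and (5.1) give $\|U\psi\|^2\ll\|\psi\|^2/B$. The same argument for $S'$ gives $\sum_\chi\|v_\chi\|_2^2\ll\|v\|^2/B$.

Now suppose that $\psi$ involves only the characters in $\sum'$. Expanding $|U\psi|^2$ produces two halves of $S$. They cut $S$ into four independent Poisson processes of intensity $1/(4p)$. Let $d$ be the part in both halves, and $d_1$ the part in the first only. Then
$$\|U\psi\|^2\le\mathbb E|\Psi(\log d+\xi_1,d)|^2,\qquad\Psi(s,r)=\mathbb E\,\gamma(d_1)\psi(s+\log d_1+\xi_2,rd_1).$$
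The convolution $\psi\mapsto\Psi$ has multiplier of modulus
$$|\mathbb Ee^{it\xi_2}|\exp\Big(-\frac14\sum_{p\in\mathcal P}\frac{1-\Re\,\gamma(p)\chi(p)p^{it}}p\Big)\le e^{-V/16}.$$
For $|t|\le T^4$ this holds because $\chi$ is not induced by an exceptional character. For $|t|>T^4$ the first factor is at most $2/T$. Hence $\|\Psi\|^2\lesssim B^{-1/8}\|\psi\|^2$.

The event $\log d+\xi_1\le B^{7/8}$ has probability $O(B^{-1/32})$, since $d$ then has no prime above $\exp(B^{7/8})$. On this event $|\Psi|^2\ll\|\psi\|^2/B$, by (5.1) for $d_1$ and the support of $\psi$. Off this event, the density in (5.1) is $O(B^{-29/32})$. Therefore $\|U\psi\|^2\lesssim B^{-33/32}\|\psi\|^2$, and so $\sum'\|u_\chi\|_2^2\lesssim B^{-33/32}\|u\|^2$.

Since $\Phi_j(s,t)\ll1_{|s-t|\le1}$, the form (5.5) is $\lesssim B^{-1/64}\|u\|\|v\|/\varphi(j)$. This proves (5.4).

### 5.3. Truncation and sampling

A *link* is a pair of subsets $b,a$ of the points of $S,S'$ with $j\mid a-b$ and $\Phi_j(\log b,\log a)\ne0$. Let $\mathcal G_0=\{S:0.99\log B\le|S|\le2\log B\}$. Let $\Theta_j(S,S')$ indicate that $S,S'\in\mathcal G_0$ and that there are at least two links.

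Given $|S|$ and $|S'|$, the points are independent with law $1/(pV)$. By Brun–Titchmarsh, each lies in a given class modulo $j$ with probability $O(1/\varphi(j))$. Of two distinct links, one contains a point that the other lacks, and both are nonempty. So both congruences hold with probability $O(\varphi(j)^{-2})$. There are $B^{O(1)}$ choices of subsets, and hence $\sum_j\mathbb E\Theta_j\le B^{O(1)}/T$.

Let $\mathcal G$ consist of those $S\in\mathcal G_0$ with
$$\sum_j\mathbb E_{S'}[\Theta_j(S,S')+\Theta_j(S',S)]\le T^{-1/2}.\tag{5.6}$$
Markov's inequality and the Poisson tail bound give $\mathbb P(S\notin\mathcal G)\ll B^{-10^{-5}}$. Put
$$A_j=1_{S,S'\in\mathcal G}\big((1-\Theta_j)K_j-K_j^\sharp\big),\qquad D_j=K_j^+\,(1_{S\notin\mathcal G}+1_{S'\notin\mathcal G}+\Theta_j).$$
Then $|K_j-K_j^\sharp-A_j|\le D_j$. By (5.3) and $K_j^+\ll B^2$,
$$\sum_j\mathbb ED_j\lesssim B^{-10^{-5}}.\tag{5.7}$$

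Take independent Poisson sets $S_1,\dots,S_H$. Let $\mathbf A$ be the $H\times H$ matrix with entry $A_j(S_i,S_{i+hj})$ at $(i,i+hj)$, and zeros elsewhere. A single link between sets in $\mathcal G$ contributes
$$\ll B^2\,2^{-|S|-|S'|}\nu(c)Z\le B^{2-2.96\log2}\le B^{-1/20},$$
and $K_j^\sharp$ is pointwise negligible. So Lemma 6 applies with $\tau\ll B^{-1/20}$ and, by (5.3), $\sigma^2\lesssim B^{-1/20}$. We may take $\lambda\lesssim B^{-1/64}$, by (5.4) together with Schur's test and (5.6) for the terms containing $\Theta_j$. With $k=\lceil\log H\rceil$ we get
$$(\mathbb E\|\mathbf A\|^{2k})^{1/2k}\lesssim B^{-1/64}.\tag{5.8}$$

### 5.4. Return to the integers

Define $A_j(N),D_j(N),\mathbf A(N)$ using the actual sets $S(N+i)$ and the actual weights $Z$. In the *residue model*, $N$ has independent uniform residues modulo the primes of $\mathcal P$.

**Claim.** In the residue model, the joint law of the sets $S_i=S(N+i)$, $i\le H$, and the weights $Z$ of all their links is within total variation $O(P^{-1/2})$ of the independent model.

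*Proof.* First reveal, for each $p$, which $N+i$ it divides, if any. The sets $S_i$ are within $O(H^2/P)$ of independent Poisson sets. Outside probability $O(H^2/P)$ they are disjoint sets of size at most $B^{3\delta}/100$. There are then at most $P^{1/50}$ links.

A link from $i$ to $i'=i+hj$ has a rational *root* $\zeta=hb/c-i$. Its weight $Z$ depends on the primes $p\nmid c\Pi$ with $N\equiv\zeta\pmod p$. Since $a/b=(\zeta+i')/(\zeta+i)$ and $(a,b)=1$, the root and the endpoints determine the link.

If two links share a root, the second therefore has an endpoint that the first lacks. Given the first link and the second's endpoints, the set there must contain a prescribed product of size at least $e^{B-1}$. For independent sets this has total probability $\ll H^4e^{2V}e^{-B}$, because $\mathbb E2^{|S|}=e^V$. We may thus assume that the roots are distinct.

Call $p$ *bad* if it lies in some $S_i$, divides some $c\Pi$, or divides the numerator of a difference of two roots. There are at most $P^{1/10}$ bad primes. In the residue model, a prime in some $S_i$ contributes to no $Z$, by the definition of $\Pi$. For every other prime, $N$ is uniform on $p-H$ classes. So in either model, bad primes contribute to some weight with probability $O(P^{1/10+1/50-1})$.

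For the remaining $p$, the roots are distinct classes among those $p-H$. Their indicators are within $O(P^{1/10}/p^2)$ of independent Poisson variables of mean $1/p$. Summing over $p$ proves the claim. ∎

Each of $A_j(N)$ and $D_j(N)$ is a sum of at most $e^{3B^2}$ terms, indexed by $(a,b)$. Each term is $O(B^2)$ and involves at most three classes modulo each prime. So $\operatorname{tr}(\mathbf A\mathbf A^*)^k$ is a sum of at most $e^{B^3}$ terms of size at most $e^B$, each involving at most $6k$ classes per prime.

By (2.1), the means of $D_j$ and of this trace over $\mathcal I$ equal their means in the residue model up to $O(e^{-B})$. Moreover, the trace is always at most $\exp(O(B^{2\delta}))=P^{o(1)}$. The Claim now gives
$$\frac1{|\mathcal I|}\sum_{N\in\mathcal I}\|\mathbf A(N)\|^{2k}\le H\,\mathbb E\|\mathbf A\|^{2k}+P^{-1/3}.$$
By (5.8), the mean of $\|\mathbf A(N)\|$ over $\mathcal I$ is $\lesssim B^{-1/64}$. In the same way, (5.7) holds for the mean of $\sum_jD_j(N)$.

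Finally, take $u_i=G_1(N+i)1_{H/3<i\le2H/3}$ and $v_i=G_2(N+i)$. Then
$$\sum_{N\in\mathcal I}u^{\mathsf T}\mathbf A(N)v=\frac H3\sum_{N\in\mathcal I}\sum_jA_j(N)G_1(N)G_2(N+hj)+O(H^3B^2),$$
while $|u^{\mathsf T}\mathbf A(N)v|\le H\|\mathbf A(N)\|$. This proves Proposition 9, and with it Theorem 2. ∎

## 6. Proof of Theorem 1

Put $n'=a_2\ell_1(n)$ and $h=a_1b_2-a_2b_1$, so that $n'+h=a_1\ell_2(n)$. The additive function $\tilde f(m)=f(m/(m,a_2))$ satisfies $\tilde f(n')=f(\ell_1(n))$ and $E_{\tilde f}\asymp E_f$. Treating $g$ likewise reduces the problem to the forms $n$ and $n+h$.

The finitely many relevant values of $f$ and $g$, together with $k,l$, generate a free abelian group. Apply a homomorphism to $\mathbb Z$ that kills none of the nonzero $f(p),g(p)$. Thus, as in [Ha], we may assume that $f,g,k,l$ are integer-valued.

Put $g_\theta=e(\theta f)$. The following sumset argument goes back to Halász [Ha] and Ruzsa [Ruz]; see also [M].

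**Lemma 10.** For $m\ge1$, the set $A=\{\theta\in\mathbb R/\mathbb Z:M(g_\theta;x)\le m\}$ has measure $\ll\sqrt{m/E_f(x)}$.

*Proof.* Suppose $|A|>0$ and put $s=\lceil1/|A|\rceil$. We must show that $E_f(x)\ll s^2m$. We may assume that $x$ is large and $s^2m\le10^{-3}\log\log x$.

The set $A$ is compact, so by Kneser's inequality its $s$-fold sumset is the whole circle. We use the triangle inequality for $\mathbb D$, and the fact that passing to a primitive character at most doubles $\mathbb D^2$. For every $\theta$ they give a primitive $\chi_\theta$ of conductor $\le(\log x)^s$ and $|t_\theta|\le sx^2$ with
$$\mathbb D(g_\theta,\chi_\theta n^{it_\theta};x)\le D:=s\sqrt{2m}.$$
For $\chi=\chi_\theta\chi_{\theta'}\bar\chi_{\theta+\theta'}$ and $\tau=t_\theta+t_{\theta'}-t_{\theta+\theta'}$, it follows that $\mathbb D(1,\chi n^{i\tau};x)\le3D$.

The Vinogradov–Korobov estimate (see [F]) gives $|L(1+1/\log x-i\tau,\chi)|\ll(\log x)^{3/4}$ for moduli $\le e^{\sqrt{\log x}}$ and $|\tau|\le x^3$, unless $\chi$ is principal and $|\tau|\le1$. That bound would force $9D^2\ge\frac14\log\log x-O(1)$, which is false. So $\chi$ is principal and $|\tau|\le1$.

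For $|\tau|\le1$ we have $\mathbb D(1,n^{i\tau};x)^2=\log(1+|\tau|\log x)+O(1)$. Hence $\log(1+|\tau|\log x)\ll D^2$.

The map $\theta\mapsto\chi_\theta$ is a homomorphism from a divisible group with finite image, so it is trivial. Taking $\theta'=\theta$ gives $2\sup|t_\theta|\le\sup|t_\theta|+\sup|\tau|$, so $\sup|t_\theta|\le\sup|\tau|$. Therefore $\mathbb D(g_\theta,1;x)^2\ll D^2$ for every $\theta$. The integral of the left side over $\theta$ is $E_f(x)-1$. ∎

Summing over $m$ gives $\int_0^1e^{-\kappa M(e(\theta f);x)}d\theta\ll E_f(x)^{-1/2}$, and likewise for $g$. Put
$$C(\theta,\theta')=\sum_{n\le x}e\big(\theta f(n)+\theta'g(n+h)\big).$$
The two counts in Theorem 1 are at most $\iint|C(\theta,\theta')|\,d\theta\,d\theta'$ and $\int|C(\theta,-\theta)|\,d\theta$ respectively. By Theorem 2, the first is $\ll x(E_fE_g)^{-1/2}$ and the second is $\ll x\min(E_f^{-1/2},E_g^{-1/2})$. ∎

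## 7. Proof of Theorem 3

Let $Q=\prod Q_j$, with root-counting function $\rho$. We use the classical estimates $\rho(p^\nu)\ll1$ and $\sum_{p\le y}\rho_j(p)(\log p)/p=\log y+O(1)$.

**(a)** We use a friable decomposition, as in [G], but apply the concentration bound directly to a product measure. As in §6 we may assume that the $f_j$ are integer-valued; this does not increase the number of values they take in the relevant range.

For $u=1,2,4,\dots$ put $t_u=y^{1/(100u)}$. Let $\mathbf a_u(n)$ be the tuple of $t_u$-friable parts of the $Q_j(n)$, and write $|\mathbf a|$ for the product of the entries. Let $\pi_u$ be the law of $\mathbf a_u(n)$ for Haar-random $n\in\prod_p\mathbb Z_p$.

Suppose that $|\mathbf a|\le y^{1/10}$, $d\le y^{1/5}$ and $P^-(d)>t_u$. Fixing $n$ modulo $d|\mathbf a|^2$ and applying the upper-bound sieve gives
$$\#\{x<n\le x+y:\mathbf a_u(n)=\mathbf a,\ d\mid Q(n)\}\ll y\,\pi_u(\mathbf a)\rho(d)/d.\tag{7.1}$$

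Classify $n$ by the least $u$ with $|\mathbf a_u(n)|\le y^{1/10}$. Let $C$ be a large constant. If $t_u<e^{4C}$, then $Q(n)$ is divisible by a power $\ge y^{c}$ of a bounded prime, for some $c=c(C)>0$. Such $n$ number $O(y^{1-c})$.

Otherwise put $\alpha=C/\log t_u\le\frac14$. If $u>1$, there is $d\mid Q(n)$, composed of primes in $(t_u,t_u^2]$, with $y^{1/10}<|\mathbf a_u|d\le y^{1/5}$. Hence $1\le e^{-10Cu}(|\mathbf a_u|d)^\alpha$. Over such $d$ we have $\sum\rho(d)d^{\alpha-1}\ll_C1$. By (7.1), the number of $n$ in class $u$ with $\mathbf a_u(n)=\mathbf a$ is
$$\ll_C y\,e^{-10Cu}\pi_u(\mathbf a)|\mathbf a|^\alpha.$$
This also holds for $u=1$, on taking $d=1$.

The measure $\pi_u(\mathbf a)|\mathbf a|^\alpha$ is a product over primes and has mass $O_C(1)$. Normalise it. Each large $p\le t_u$ divides no $a_j$ with probability $\ge\frac12$. With probability $\gg\rho_j(p)/p$, it divides $a_j$ exactly once and divides no other entry. So the characteristic function of $(f_j(a_j))_j$ is
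$$\ll\exp\Big(-c'\sum_j\sum_{p\le t_u}\frac{\rho_j(p)}p\big(1-\cos2\pi\theta_jf_j(p)\big)\Big)$$
for some $c'>0$. By Hölder's inequality and $\int_0^1e^{-E(1-\cos2\pi\theta)}d\theta\ll(1+E)^{-1/2}$, its integral over $[0,1]^r$ is
$$\ll\prod_jE_{f_j}(t_u;\rho_j)^{-1/2}\ll u^r\prod_jE_{f_j}(x;\rho_j)^{-1/2}.$$
This bounds the probability of any one value of $(f_j(a_j))_j$.

If $t_u\ge x^{1/\log\log\log x}$, then $(*)$ and the equations $f_j(Q_j(n))=k_j$ leave only $\mathfrak V^{O(u)}$ possible values. The exponent does not depend on $C$. For large $C$ the series $\sum_ue^{-10Cu}\mathfrak V^{O(u)}u^r$ converges, so these classes satisfy (1.1).

The other classes have $u>\frac\varepsilon{100}\log\log\log x$. Together they contain $O(y(\log\log x)^{-C\varepsilon/10})$ integers, which is acceptable for large $C$.

**(b)** We have $\sum_{x<n\le x+y}\log|Q_1(n)|=(\deg Q_1)\,y\log x+O(y)$. The primes $p\le y$ contribute at most $y\log y+O(y+\pi(y)\log x)=y\log y+O(y)$. The difference is $\gg y\log x$. So $\gg y$ of the values $Q_1(n)$ have a prime factor $p_n>y$.

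A prime above $y$ divides at most $\deg Q_1$ of these values, and each value has $O(1)$ such prime factors. We can therefore greedily select $\gg y$ of these $n$ so that no two values $Q_1(n)$ share a prime above $y$.

Let $f_1$ be strongly additive. Put $f_1(p_n)=1-\#\{p:p\mid Q_1(n)\}$ for the selected $n$, and $f_1(p)=1$ at every other prime. Then $f_1(Q_1(n))=0$ for each selected $n$. Since $f_1(p)=1$ for $p\le y$, we have $E_{f_1}(x;\rho_1)=\log\log x+O(1)$. ∎

## References

- [EPS] P. Erdős, C. Pomerance, A. Sárközy, *On locally repeated values of certain arithmetic functions III*, Proc. Amer. Math. Soc. 101 (1987).
- [F] K. Ford, *Vinogradov's integral and bounds for the Riemann zeta function*, Proc. London Math. Soc. 85 (2002).
- [G] É. Goudout, *Concentration simultanée de fonctions additives*, arXiv:1809.06599.
- [Ha] G. Halász, *On the distribution of additive arithmetic functions*, Acta Arith. 27 (1975).
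- [HR] H. Helfgott, M. Radziwiłł, *Expansion, divisibility and parity*, arXiv:2103.06853.
- [Hu] S. D. Hughes, *Two-point Chowla and multiplicative functions at shifted primes*, arXiv:2612.15815.
- [L] J. D. Lichtman, *Improved bounds for the binary Chowla conjecture*, arXiv:2611.28392.
- [M] A. P. Mangerel, *On equal consecutive values of multiplicative functions*, arXiv:2306.09929.
- [MRT] K. Matomäki, M. Radziwiłł, T. Tao, *An averaged form of Chowla's conjecture*, Algebra Number Theory 9 (2015); corrected version arXiv:1503.05121.
- [MT] H. Maier, G. Tenenbaum, *On the set of divisors of an integer*, Invent. Math. 76 (1984).
- [O1] OpenAI, *Ordinary two-point correlations of multiplicative functions*, preprint (2026), github.com/openai/math.
- [O2] OpenAI, *The joint Dickman law for consecutive integers*, preprint (2026), github.com/openai/math.
- [P] C. Pilatte, *Improved bounds for the two-point logarithmic Chowla conjecture*, arXiv:2310.19357.
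- [Rud] M. Rudelson, *Random vectors in the isotropic position*, J. Funct. Anal. 164 (1999).
- [Ruz] I. Z. Ruzsa, *On the concentration of additive functions*, Acta Math. Acad. Sci. Hungar. 36 (1980).
- [S] P. Shiu, *A Brun–Titchmarsh theorem for multiplicative functions*, J. reine angew. Math. 313 (1980).
- [T] T. Tao, *The logarithmically averaged Chowla and Elliott conjectures for two-point correlations*, Forum Math. Pi 4 (2016).
- [TT] T. Tao, J. Teräväinen, *Quantitative correlations and some problems on prime factors of consecutive integers*, arXiv:2512.01739.
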